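\documentclass[10pt, reqno]{amsart}
\usepackage[a4paper, centering]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\bbF}{\mathbb{F}} \nc{\bbP}{\mathbb{P}} \nc{\bbQ}{\mathbb{Q}} \nc{\bbZ}{\mathbb{Z}}
\nc{\calE}{\mathcal{E}} \nc{\calI}{\mathcal{I}} \nc{\calL}{\mathcal{L}}
\nc{\calO}{\mathcal{O}} \nc{\calT}{\mathcal{T}}
\nc{\frakm}{\mathfrak{m}}
\nc{\sfS}{\mathsf{S}}
\nc{\pf}{\mathrm{pf}}
\nc{\et}{\mathrm{\acute{e}t}}
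\nc{\Spec}{\on{Spec}} \nc{\Hom}{\on{Hom}} \nc{\diag}{\on{diag}}
\nc{\Gr}{\mathrm{Gr}} \nc{\Grass}{\mathrm{Grass}} \nc{\WCart}{\mathrm{WCart}}
\nc{\GL}{\mathrm{GL}} \nc{\SL}{\mathrm{SL}}
\numberwithin{equation}{section}

\begin{document}

\title{Wild singularities of Witt flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over every $p$-adic field, Schubert varieties in Witt vector affine Grassmannians have singularities which do not occur in equicharacteristic. Their perfect local rings are in general not splinters, so they admit no strongly $\varphi$-regular deperfection, even after completion. The obstruction is a Frobenius-fixed class in coherent cohomology, which we extract from prismatic Chern classes and detect on elements of order $p$. As a consequence, the range in which Cass--Louren\c{c}o proved global $+$-regularity is optimal over $\bbQ_p$ for odd $p$, and optimal up to a factor of $2$ in general. We also give a negative answer to their question on abstract Demazure varieties.
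\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a complete discretely valued field with ring of integers $O$, uniformizer $\pi$, and algebraically closed residue field $k$ of characteristic $p>0$. Local fields such as $\bbQ_p$ enter through their completed maximal unramified extensions. We write $\varphi$ for the absolute Frobenius. The affine Grassmannian $\Gr_G$ of a split reductive group $G$ over $O$ is the union of its Schubert varieties $\sfS_\lambda$, which are perfections of projective varieties by Zhu \cite{Zhu17} and Bhatt--Scholze \cite{BS17}. If $F$ has characteristic $p$, their singularities are very mild: they have globally $\varphi$-regular deperfections, see \cite{Cas22, FHLR25, CL25}.

If $F$ has characteristic $0$, the varieties $\sfS_\lambda$ look the same in many respects. They have the same combinatorics, and even the same $\ell$-adic Hecke categories by \cite{Zhu17, Ban23}. Moreover, Cass--Louren\c{c}o \cite[Theorem 5.3]{CL25} proved that $\sfS_\lambda$ has a globally $\varphi$-regular, and in particular globally $+$-regular, deperfection as long as the action of $G(O)$ factors through $G(O/p)$. Beyond this range their argument breaks down, because the available deperfections involve uncontrolled Frobenius twists. It is therefore natural to wonder whether the difficulty lies in the choice of a deperfection or in the singularities themselves.

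In this paper we show that it lies in the singularities. We first explain the notion of $+$-regularity that we use for perfect schemes, then our main results and the characteristic class behind them, and finally a result on abstract Demazure varieties.

\subsection{Perfect splinters}

The lack of a notion of global $+$-regularity for perfect schemes is pointed out in \cite[\S 4.3]{CL25}. We use the splinter condition in the non-noetherian form of Antieau--Datta \cite{AD21}: we call $X$ \emph{globally $+$-regular} if $\calO_X\to f_*\calO_Y$ splits for every finite surjection $f\colon Y\to X$ of finite presentation, and we call a ring a \emph{splinter} if its spectrum has this property. For perfect varieties, the condition descends along Stein factorizations, implies $\varphi$-rationality, and holds as soon as it holds for a single deperfection. Its failure thus rules out all deperfections at once. Our test for failure is that the groups $H^i(U,\calO_U)$, for $U\subset X$ open and $i>0$, contain no nonzero $\varphi$-fixed element when $X$ is globally $+$-regular.

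\subsection{Affine Schubert varieties}

From now on, $F$ has characteristic $0$ and absolute ramification index $e$. Since $F(\mu_p)=F((-p)^{1/(p-1)})$ and $k$ is algebraically closed, we have positive integers
\begin{equation}
d:=[F(\mu_p):F]=\frac{p-1}{\gcd(e,p-1)},\qquad j:=\frac{de}{p-1}.
\end{equation}
Throughout the paper we set
\begin{equation}\label{eq_m}
m:=\begin{cases} 2, & e=1 \text{ and } p>2,\\ e+j+1, & \text{otherwise.}\end{cases}
\end{equation}
Note that $m\leq 2e+1$, and that $m=\frac{pe}{p-1}+1$ if $\mu_p\subset F$. Our main result is the following.

\begin{theorem}\label{thm_local}
Let $G=\SL_n$ with $n\geq 6d$, and let $\lambda=(\lambda_1,\dots,\lambda_n)$ be a dominant coweight with $\lambda_d-\lambda_{d+1}\geq m$ and $\lambda_{n-d}-\lambda_{n-d+1}\geq m$. Then the local ring of the perfect scheme $\sfS_\lambda$ at the origin $o\in \Gr_G$ is not a splinter.
\end{theorem}

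This applies to every $p$-adic field, and to every sufficiently regular $\lambda$ once $n\geq 6d$. Since strongly $\varphi$-regular rings are splinters, we obtain new singularities.

\begin{corollary}\label{cor_new}
In the situation of Theorem \ref{thm_local}, no deperfection of a neighborhood of $o$ is a splinter. The singularity $(\sfS_\lambda,o)$ is not perfectly smoothly equivalent to a point on the perfection of a strongly $\varphi$-regular variety, and in particular not to a point on any affine Schubert variety in equicharacteristic.
\end{corollary}

The obstruction also survives completion, see Proposition \ref{prop_flat}. Global $+$-regularity fails in smaller rank and for more general groups.

\begin{theorem}\label{thm_global}
Let $G$ be split with simply connected derived group, and let $\alpha$ be a simple root. Assume one of the following.
\begin{enumerate}
\item $\mu_p\subset F$, and $\alpha$ is an endpoint of a simple edge of the Dynkin diagram.
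\item $G$ is one of $\GL_n$, $\mathrm{Sp}_{2n}$, $\mathrm{Spin}_{2n}$, $\mathrm{Spin}_{2n+1}$, and $\alpha=\varepsilon_r-\varepsilon_{r+1}$ with $d\leq r\leq n-2d$.
\end{enumerate}
If $\lambda$ is dominant and $\langle\alpha,\lambda\rangle\geq m$, then $\sfS_\lambda$ is not globally $+$-regular.
\end{theorem}

For instance, let $\mu_p\subset F$, which is automatic for $p=2$, and let $G$ be simply connected of type $A_{n\geq 2}$, $D_n$, $E_n$ or $F_4$. Then only finitely many $\sfS_\lambda$ are globally $+$-regular. To compare with \cite{CL25}, take $G=\GL_n$ and $\lambda=(a^r,0^{n-r})$ with $r$ as in (2). The action on $\sfS_\lambda$ factors through $G(O/\pi^a)$. Hence $\sfS_\lambda$ is globally $+$-regular for $a\leq e$, and by Theorem \ref{thm_global} it is not for $a>2e$. If $F$ is unramified and $p$ is odd, the two results meet: \emph{such an $\sfS_\lambda$ is globally $+$-regular if and only if the action factors through $G(O/p)$.}

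\begin{remark}
Our results neither prove nor contradict the conjecture that all $\sfS_\lambda$ are $\varphi$-rational, see \cite[Conjecture 1.3]{CL25}. The classes we construct lie in local cohomology of degree $2d+1$ along a subvariety of codimension $2$, whereas $\varphi$-rationality concerns degrees up to the codimension. They do show that the conjecture cannot be strengthened to $\varphi$-regularity or $+$-regularity, whether global or local.
\end{remark}

\subsection{A Frobenius-fixed Chern class}

Let $O'$ be the ring of integers of $F(\mu_p)$. The cyclic group $\Gamma:=\mu_p(O')$ of order $p$ acts on $O'\simeq O^d$, so it is a subgroup of $\GL_d(O)$. This subgroup is the source of all the above phenomena. We write $L^m$ for the perfect Greenberg transform of level $m$, so that $L^m\GL_r(k)=\GL_r(O/\pi^m)$.

\begin{theorem}\label{thm_class}
There are classes $\kappa_r\in H^{2d}(BL^m\GL_r,\calO)$ for $r\geq 1$ such that $\varphi(\kappa_r)=\kappa_r$, the class $\kappa_{r+1}$ restricts to $\kappa_r$, and the restriction of $\kappa_d$ to $\Gamma$ is nonzero in $H^{2d}(\Gamma,k)$.
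\end{theorem}

For $d=1$, the level $m$ is familiar from Serre's study of the unit group \cite{Ser61}: it is the first level at which the $p$-th power map has a graded piece that is an Artin--Schreier isogeny. In general, we start from the prismatic Chern class $c_d$ of Bhatt--Lurie \cite{BL22a}, which is fixed by Frobenius only up to a twist. We evaluate it on an explicit infinitesimal point of the prismatization of $O/\pi^m$, and observe that one coefficient of the result is fixed on the nose. The prismatic cohomology of the rings $O/\pi^m$ has been studied in depth by Antieau--Krause--Nikolaus \cite{AKN24}, but we do not need their computations. For the optimal value $m=2$ we also use the $\mu_p$-symmetry of the prismatization, an idea going back to Drinfeld \cite{Dri24} and \cite{BL22a}, compare with Bhatt--Gee--Kisin \cite{BGK26}.

It remains to see that $\kappa_r$ does not die on a suitable open subset of $\sfS_\lambda$. For this we map a wild quotient singularity for the group $\Gamma$ into $\sfS_\lambda$. The fact that group cohomology survives near a fixed point is the mechanism of Ellingsrud--Skjelbred \cite{ES80}, used in the perfect setting in \cite{BBK23}.

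\subsection{Abstract Bott--Samelson--Demazure--Hansen varieties}

A BSDH variety in the sense of \cite[Definition 4.1]{CL25} is a tower of Zariski locally trivial $\bbP^1$-bundles with sections. Cass--Louren\c{c}o ask in \cite[Question 4.15]{CL25} whether the Stein factorization of a semi-ample line bundle on a perfect BSDH variety is always $\varphi$-rational. Without a group action, even Cohen--Macaulayness can fail.

\begin{theorem}\label{thm_bsdh}
For every $p$, there is a perfect BSDH threefold with a big and semi-ample line bundle whose Stein factorization is not Cohen--Macaulay, and hence not $\varphi$-rational.
\end{theorem}

\section{Global \texorpdfstring{$+$}{+}-regularity for perfect schemes}

In this section we record the formal properties of the splinter condition and explain our obstruction to it. All schemes are quasi-compact and quasi-separated over $\bbF_p$. We write $X^{\pf}$ for the perfection of $X$. A deperfection of a perfect scheme $X$ is a noetherian scheme $X_0$ with $X_0^{\pf}\simeq X$.

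\subsection{Basic properties}

\begin{definition}
A \emph{finite cover} of $X$ is a finite surjective morphism $f\colon Y\to X$ of finite presentation. We say that $X$ is \emph{globally $+$-regular} if $\calO_X\to f_*\calO_Y$ splits in $\calO_X$-modules for every finite cover.
\end{definition}

We stress that $Y$ need not be perfect when $X$ is. For normal varieties, this is the notion of \cite{BMP+23} with zero boundary. Recall from \cite[\S 2]{CL25} that a perfect variety is Cohen--Macaulay if each of its local rings $(R,\frakm)$ has $H^i_\frakm(R)=0$ for $i<\dim R$, and $\varphi$-rational if moreover $H^{\dim R}_\frakm(R)$ is a simple $R[\varphi]$-module.

\begin{lemma}\label{lem_basic}
Let $X$ be globally $+$-regular.
\begin{enumerate}
\item The perfection $X^{\pf}$ is globally $+$-regular.
\item If $f\colon X\to S$ satisfies $f_*\calO_X=\calO_S$, then $S$ is globally $+$-regular.
\item If $X$ is the perfection of a finite type $k$-scheme, then its local rings are splinters and $X$ is $\varphi$-rational.
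\end{enumerate}
\end{lemma}

\begin{proof}
A finite cover of $X^{\pf}=\lim_\varphi X$ descends to one of the terms of the limit, and we can pull back a splitting from there. This gives (1). For (2), pull back a finite cover of $S$ to $X$ and apply $f_*$ to a splitting.

For (3), let $R$ be a local ring of $X$. A finite cover of $\Spec R$ comes from a finite cover of an open subset $U_0$ in some finite type deperfection $X_0$. By Zariski's main theorem the latter extends to a finite $X_0$-scheme, which we make surjective by adding a copy of $X_0\setminus U_0$. Hence $R$ is a splinter.

Write $R=R_0^{\pf}$ with $R_0$ reduced and essentially of finite type, and let $R_1$ be the normalization of $R_0$. There is an $R_0$-linear map $R_1\to R$ with $1\mapsto 1$, and clearing denominators shows that $R_1\subset R$. So we may assume that $R_0$ is a normal domain. Its absolute integral closure $R^+$ is a filtered colimit of finite covers of $R$, so $H^i_\frakm(R)\to H^i_\frakm(R^+)$ is injective. The target vanishes for $i<\dim R$ by \cite{HH92}, and the tight closure of zero in $H_{\frakm}^{\dim R}(R_0)$ dies in it by \cite{Smi94}. Thus $R_0$ is $\varphi$-nilpotent, and we conclude by \cite[Lemma 2.21]{CL25}.
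\end{proof}

\subsection{An obstruction}

The next statement is an instance of the well-known principle that Frobenius-fixed classes are killed by finite covers, compare with \cite{HH92, Bha12}.

\begin{proposition}\label{prop_obstruction}
Let $X$ be topologically noetherian and globally $+$-regular. Let $U\subset X$ be open, $i>0$, and $\eta\in H^i(U,\calO_U)$ with $\varphi(\eta)=\eta$. Then $\eta=0$.
\end{proposition}

\begin{proof}
Let $X^+$ be the disjoint union of the absolute integral closures of the irreducible components of $X$, and let $U^+$ be the preimage of $U$. The local rings of $U^+$ are strictly henselian, so its \'etale cohomology agrees with its Zariski cohomology. Constant sheaves on irreducible spaces are flasque, hence $H^i_{\et}(U^+,\bbF_p)=0$. By the Artin--Schreier sequence $\eta$ comes from $H^i_{\et}(U,\bbF_p)$, so it vanishes on $U^+$.

The integral surjection $X^+\to X$ is a cofiltered limit of finite covers by \cite[Tag 09YZ]{Sta}. Therefore $\eta$ already vanishes in $H^i(U,f_*\calO_Y)$ for some finite cover $f\colon Y\to X$. As $\calO_X\to f_*\calO_Y$ splits, we get $\eta=0$.
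\end{proof}

\section{A Frobenius-fixed Chern class}

The goal of this section is to prove Theorem \ref{thm_class}. For a perfect $k$-algebra $R$, put $W_O(R)=W(R)\otimes_{W(k)}O$. For a smooth $O$-scheme $Z$, we have the perfect $k$-schemes
\begin{equation}
L^mZ(R)=Z(W_O(R)/\pi^m),\qquad L^+Z(R)=Z(W_O(R)),
\end{equation}
see \cite[\S 1.1]{Zhu17}. The cohomology of a classifying stack $BH$ is always computed on the simplicial scheme $H^\bullet$.

\subsection{Recollections on prismatization}

Let $D$ be a $k$-algebra. A Witt vector $\xi=(\xi_0,\xi_1,\dots)\in W(D)$ with $\xi_0$ nilpotent and $\xi_1$ invertible defines a Cartier--Witt divisor, and locally all of them arise in this way. For a bounded $p$-adic formal scheme $X$, a $D$-point of the prismatization $\WCart_X$ consists of a Cartier--Witt divisor $\xi$ and a point of $X$ with values in the animated quotient $W(D)/^L\xi$, see \cite[Definition 3.1]{BL22b}. This stack carries the Breuil--Kisin line bundles $\calO\{i\}$ and the Hodge--Tate divisor $\calI\to\calO$. We need the following results of Bhatt--Lurie.

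\begin{enumerate}
\item[(a)] If $X$ is smooth and affine over $\bbZ_p$, then $R\Gamma(\WCart_X,\calO\{i\})$ is the twisted absolute prismatic cohomology of $X$, see \cite[\S 8]{BL22b}.
\item[(b)] The Frobenius lift satisfies $\varphi^*\calO\{1\}\simeq \calI^{-1}\{1\}$, see \cite[\S 2]{BL22a}.
\item[(c)] The universal bundle on $B\GL_r$ has Chern classes in syntomic cohomology, which satisfy the Whitney formula, see \cite[\S\S 9.2--9.3]{BL22a}. By the definition of syntomic cohomology, their images $c_i\in H^{2i}(\WCart_{\GL_r^\bullet},\calO\{i\})$ are equalized by the Frobenius and the natural map $\calO\{i\}\to\calI^{-i}\{i\}$.
\item[(d)] Let $C$ be a completed algebraic closure of $F$. Over $O_C$, the first Chern class is induced by the Kummer map $O_C^\times[-1]\to\bbZ_p(1)$ and the prismatic logarithm $\bbZ_p(1)\to A_{\inf}\{1\}$. The latter sends a generator $\epsilon$ to $[\epsilon^{1/p}]-1$ times a basis, see \cite[\S\S 2 and 7]{BL22a}. In particular, it is nonzero modulo $p$.
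\end{enumerate}

We now reduce modulo $p$, where the Frobenius lift becomes the absolute Frobenius. Then (b) reads $\calO\{p-1\}\simeq\calI^{-1}$, so the Hodge--Tate divisor is a section $v_1$ of $\calO\{p-1\}$. At a point given by a Witt vector $\xi$, the line bundle $\calI$ is trivialized and $v_1=\xi_0$. By (c) we have
\begin{equation}\label{eq_frob}
\varphi(c_i)=v_1^i\,c_i
\end{equation}
in the cohomology of $\calO\{pi\}$, where $\varphi\colon\calO\{i\}\to\calO\{pi\}$ is the $p$-th power map.

Let $E(u)=u^e+p\,g(u)$ be the Eisenstein polynomial of $\pi$ over $W(k)$. If $D$ is a $k[\![u]\!]$-algebra in which $u$ is nilpotent, the Breuil--Kisin prism $(W(k)[\![u]\!],(E))$ defines a $D$-point of $\WCart_O$. It is given by $\xi=E([u])$ and the map $O\to W(D)/^L\xi$ induced by $u\mapsto[u]$. Every unit of $k[\![u]\!]$ is a $(p-1)$-th power, so we can fix a basis $\tau$ of $\calO\{1\}$ over $k[\![u]\!]$ such that $v_1=u^e\tau^{p-1}$.

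\subsection{The cyclotomic representation}

Fix a generator $x$ of $H^2(\Gamma,\bbF_p)$. Then $x^d$ is a $\varphi$-fixed basis of $H^{2d}(\Gamma,k)$. The representation $O'$ is a rank $d$ vector bundle on $B\Gamma$ over $O$. Evaluating its top Chern class on the Breuil--Kisin prism modulo $p$, we get
\begin{equation}\label{eq_h}
c_d(O')=x^d\otimes h(u)\tau^d\quad\text{for some } h\in k[\![u]\!].
\end{equation}

\begin{lemma}\label{lem_order}
The power series $h$ is nonzero and vanishes to order exactly $j$.
\end{lemma}

\begin{proof}
We extend scalars along the map of prisms $W(k)[\![u]\!]\to A_{\inf}$ given by a compatible system of $p$-power roots of $\pi$. The representation $O'\otimes_OO_C$ has a filtration whose graded pieces are $d$ nontrivial characters of $\Gamma$. Each of them defines a generator of $H^2(\Gamma,\bbZ_p(1))$. By (d), its first Chern class modulo $p$ is the product of $x$ with a nonzero element of $O_C^\flat\{1\}$. As $O_C^\flat$ is a domain, the Whitney formula gives $h\neq 0$. By \eqref{eq_frob} we have $h^p=u^{de}h$, so the order of $h$ equals $de/(p-1)=j$.
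\end{proof}

\subsection{Construction of the class}

We now pass from prismatic cohomology to the coherent cohomology of Greenberg transforms.

\begin{definition}
A \emph{test point} over a $k$-algebra $D$ is a Cartier--Witt divisor $\xi$ over $D$ together with a map of animated $W(k)$-algebras $O/\pi^m\to W(D)/^L\xi$. Test points over a $k$-stack are defined by descent.
\end{definition}

Suppose we are given a test point over $D$, and let $R$ be a perfect $k$-algebra. Since $W(R)$ is flat over $W(k)$, we obtain a map of animated rings
\begin{equation}
W_O(R)/\pi^m=W(R)\otimes^L_{W(k)}O/\pi^m\longrightarrow W(R\otimes_kD)/^L\xi,
\end{equation}
natural in $R$ and in the test point. Thus, a test point over a stack $T$ yields a simplicial map
\begin{equation}\label{eq_map}
(L^m\GL_r)^\bullet\times_kT\longrightarrow\WCart_{\GL_r^\bullet}.
\end{equation}
We only use $T=\Spec D$ and $T=[\Spec D/\mu_p]$, on which quasi-coherent sheaves have no higher cohomology. Pulling back $c_d$ along \eqref{eq_map} then gives an element
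\begin{equation}
c_d(T)\in H^{2d}(BL^m\GL_r,\calO)\otimes_kH^0(T,\calO\{d\}).
\end{equation}
It satisfies \eqref{eq_frob}, with $\varphi$ acting on both factors. By the Whitney formula, it is compatible with the inclusions $\GL_r\subset\GL_{r+1}$.

\begin{proof}[Proof of Theorem \ref{thm_class}]
We first treat the case $m=e+j+1$. Let $D=k[u]/(u^{p(j+1)})$ and $\xi=E([u])$. In $W(D)$ we have $p[u]^{j+1}=V[u^{p(j+1)}]=0$, and therefore
\begin{equation}
\xi\cdot[u]^{j+1}=[u]^m.
\end{equation}
This identity is a nullhomotopy of $\pi^m$ in $W(D)/^L\xi$. So it upgrades the Breuil--Kisin point to a test point over $T=\Spec D$. We expand
\begin{equation}
c_d(T)=\sum_{i<p(j+1)}\eta_i\otimes u^i\tau^d,\qquad \eta_i\in H^{2d}(BL^m\GL_r,\calO).
\end{equation}
Then \eqref{eq_frob} says that $\sum_i\varphi(\eta_i)\otimes u^{pi}=\sum_i\eta_i\otimes u^{i+de}$. We have $pj=j+de$ and $u^{pj}\neq0$ in $D$, so comparing the coefficients of $u^{pj}$ yields $\varphi(\eta_j)=\eta_j$. We set $\kappa_r:=\eta_j$.

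Now let $r=d$. As $\Gamma$ lies in $\GL_d(O)$, the restriction of \eqref{eq_map} to $\Gamma^\bullet\times T$ only depends on the underlying point of $\WCart_O$, which is the Breuil--Kisin point. Hence $c_d(T)$ restricts to the image of \eqref{eq_h}. By Lemma \ref{lem_order}, the restriction of $\kappa_d$ is a nonzero multiple of $x^d$.

It remains to treat the case where $e=1$ and $p$ is odd, so that $d=p-1$, $j=1$ and $m=2$. We take $\pi=p$ and
\begin{equation}
D=k[u,w]/(uw,\,u^p-w^p),\qquad \xi=[u]-p,\qquad y=-[w]-p.
\end{equation}
The algebra $D$ has the basis $1,u,\dots,u^p,w,\dots,w^{p-1}$, and $w^{p+1}=0$. In $W(D)$ we compute
\begin{equation}
\xi y=p^2+V[w^p]-V[u^p]-[uw]=p^2,
\end{equation}
so $(\xi,y)$ is a test point over $D$. For any unit $z$, the pair $(z\xi,z^{-1}y)$ defines a canonically isomorphic test point. Let the group scheme $\mu_p$ act on $D$ with weight $1$ on $u$ and weight $-1$ on $w$. If $\zeta^p=1$, then $p[\zeta]=V[\zeta^p]=p$, whence
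\begin{equation}
[\zeta]\xi=[\zeta u]-p,\qquad [\zeta]^{-1}y=-[\zeta^{-1}w]-p.
\end{equation}
Consequently, our test point descends to $T=[\Spec D/\mu_p]$.

Over $D$, the line bundle $\calO\{p-1\}=\calI^{-1}$ has a homogeneous basis $\sigma$ with $v_1=u\sigma$. Since $v_1$ is invariant, $H^0(T,\calO\{p-1\})$ is spanned by $u\sigma$ and $w^{p-1}\sigma$. We define $\kappa_r$ by writing
\begin{equation}
c_{p-1}(T)=\kappa_r\otimes u\sigma+\kappa_r'\otimes w^{p-1}\sigma.
\end{equation}
Then \eqref{eq_frob} becomes $\varphi(\kappa_r)\otimes u^p+\varphi(\kappa'_r)\otimes w^{p(p-1)}=\kappa_r\otimes u^p$. As $p$ is odd, we have $w^{p(p-1)}=0$, so $\varphi(\kappa_r)=\kappa_r$. Finally, the underlying $D$-point of $\WCart_O$ is again the Breuil--Kisin point. So the restriction of $\kappa_d$ to $\Gamma$ is the coefficient of $u$ in \eqref{eq_h}, which is nonzero by Lemma \ref{lem_order}.
\end{proof}

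\subsection{Non-vanishing on Grassmannians}\label{sec_grass}

Let $\calE$ be a vector bundle of rank $r$ on a smooth $O$-scheme $Z$. Applying $L^m$ to its frame bundle gives an $L^m\GL_r$-torsor on $L^mZ$, and hence a $\varphi$-fixed class
\begin{equation}
\kappa(\calE)\in H^{2d}(L^mZ,\calO).
\end{equation}
It commutes with pullback and does not change if we add a trivial bundle to $\calE$.

We are going to evaluate this class on the following space. Consider the affine space
\begin{equation}
\mathsf{V}=\Hom_O(O',O^{3d})\times\Hom_O(O^{3d},O')
\end{equation}
over $O$, on which $\Gamma$ acts by $\gamma(a,b)=(a\gamma^{-1},\gamma b)$. Let $\mathsf{V}^\circ\subset\mathsf{V}$ be the open subscheme where $a$ and $b$ have rank $d$. Let $A$ be the local ring of $L^+\mathsf{V}$ at the origin, and put
\begin{equation}
Y=\Spec A\cap L^+\mathsf{V}^\circ.
\end{equation}
Taking the image of $a$ defines a $\Gamma$-invariant map $\mathsf{V}^\circ\to\Grass(d,3d)$, and thus a map
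\begin{equation}
\rho\colon[Y/\Gamma]\longrightarrow L^+\Grass(d,3d)\longrightarrow L^m\Grass(d,3d).
\end{equation}

\begin{lemma}\label{lem_nonvanishing}
Let $\calT$ be the tautological subbundle on $\Grass(d,3d)$. Then $\rho^*\kappa(\calT)\neq0$.
\end{lemma}

\begin{proof}
The map $a$ identifies the pullback of $\calT$ to $\mathsf{V}^\circ$ with the constant bundle $O'$, equivariantly for $\Gamma$. So $\rho^*\kappa(\calT)$ is the image of $\kappa_d|_\Gamma\neq 0$ under
\begin{equation}
H^{2d}(\Gamma,k)\longrightarrow H^{2d}(\Gamma,A)\longrightarrow H^{2d}([Y/\Gamma],\calO).
\end{equation}
The first map is injective, because evaluation at the origin is a $\Gamma$-equivariant retraction $A\to k$. For the second one, note that $L^+\mathsf{V}$ is the spectrum of a perfected polynomial ring, so it is flat over the smooth variety $\mathsf{V}_k$. Moreover, $Y\subset \Spec A$ is the preimage of $\mathsf{V}^\circ_k$, whose complement has codimension $2d+1$. By flat base change for local cohomology, the fiber of $A\to R\Gamma(Y,\calO)$ lies in degrees $\geq 2d+1$. The same holds for its derived $\Gamma$-invariants, so the second map is injective as well.
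\end{proof}

\section{Affine Schubert varieties}

In this section we prove our main results. Let $G$ be a split reductive group over $O$ with simply connected derived group, and fix a split maximal torus inside a Borel subgroup. The affine Grassmannian $\Gr_G$ is the \'etale quotient of $LG\colon R\mapsto G(W_O(R)[1/p])$ by $L^+G$. For a dominant coweight $\mu$, let $o_\mu\in\Gr_G$ be the class of $\mu(\pi)^{-1}$, and let $\sfS_\mu$ be the closure of its $L^+G$-orbit. The opposite sign convention leads to isomorphic varieties via a Chevalley involution. Recall that $\sfS_\lambda$ is the union of the orbits of the $o_\mu$ with $\mu\leq\lambda$.

\subsection{A map to the Greenberg transform of a flag variety}

Fix a simple root $\alpha$ and a dominant coweight $\lambda$ with $\langle\alpha,\lambda\rangle\geq m$. Let $P$ be the standard maximal parabolic attached to $\alpha$, with Levi subgroup $M$, and let $\omega$ be a fundamental weight for $\alpha$. We define
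\begin{equation}
U=\bigcup_{\mu\leq\lambda,\ \langle\omega,\mu\rangle=\langle\omega,\lambda\rangle}L^+G\cdot o_\mu\subset\sfS_\lambda.
\end{equation}
This subset is open by the closure relations. If $o_\mu\in U$, then $\lambda-\mu$ is a sum of simple coroots other than $\alpha^\vee$, so that
\begin{equation}\label{eq_gap}
\langle\alpha,\mu\rangle\geq\langle\alpha,\lambda\rangle\geq m.
\end{equation}

\begin{lemma}\label{lem_q}
There is an $L^+G$-equivariant morphism $q\colon U\to L^m(G/P)$ which sends every $o_\mu\in U$ to the base point.
\end{lemma}

\begin{proof}
Let $N$ be the Weyl module of highest weight $\omega$ over $O$. The highest weight line gives a closed immersion of $G/P$ into the space $\bbP(N)$ of lines in $N$, see \cite[II.8.5]{Jan03}. If $o_\mu\in U$, then $\pi^{\langle\omega,\lambda\rangle}\mu(\pi)^{-1}$ acts on the weight space $N_\chi$ by $\pi^{\langle\omega-\chi,\mu\rangle}$. For $\chi\neq\omega$, the difference $\omega-\chi$ is a sum of simple roots in which $\alpha$ occurs, so the exponent is at least $m$ by \eqref{eq_gap}. Hence this operator is integral, and modulo $\pi^m$ it is the projection onto the highest weight line.

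Now let $g\in LG(R)$ lift an $R$-point of $U$, and consider the operator $g'=\pi^{\langle\omega,\lambda\rangle}g$ on $N\otimes_O W_O(R)[1/p]$. Since $R$ is reduced, Teichm\"uller expansions show that membership in $\pi^iW_O(R)$ can be tested at geometric points of $\Spec R$. By the previous paragraph, the entries of $g'$ thus lie in $W_O(R)$ and generate the unit ideal, while its $2\times2$ minors are divisible by $\pi^m$. So the image of $g'$ modulo $\pi^m$ is a direct summand of rank one. It is independent of the lift $g$, and it satisfies the equations of $G/P$ because it does so at geometric points. By \'etale descent, this defines $q$.
\end{proof}

\subsection{Failure of global $+$-regularity}

\begin{proposition}\label{prop_global}
Assume that there are a vector bundle $\calE$ on $G/P$ and an $O$-morphism $\Grass(d,3d)\to G/P$ along which $\calE$ pulls back to the sum of $\calT$ and a trivial bundle. Then $q^*\kappa(\calE)\in H^{2d}(U,\calO)$ is nonzero.
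\end{proposition}

\begin{proof}
By Lemma \ref{lem_nonvanishing}, the pullback of $\kappa(\calE)$ to $L^+(G/P)$ is nonzero. Let $\mu$ be the smallest $M$-dominant coweight that is congruent to $\lambda$ modulo the coroot lattice of $M$. It is minuscule or central for $M$, and $\lambda-\mu$ is a sum of simple coroots of $M$. So \eqref{eq_gap} holds, $\mu$ is dominant for $G$, and $o_\mu\in U$.

The orbit $Q=L^+M\cdot o_\mu$ is the perfection of a partial flag variety of $M_k$, hence $R\Gamma(Q,\calO)=k$. Since $\mu$ is dominant, the positive loop group of the unipotent radical of $P$ fixes $o_\mu$. Therefore $Q$ is stable under $L^+P$, and we get a map
\begin{equation}
Q':=L^+G\times^{L^+P}Q\longrightarrow U.
\end{equation}
By Lemma \ref{lem_q}, its composition with $q$ is the projection $Q'\to L^+(G/P)\to L^m(G/P)$. The first of these arrows is a Zariski locally trivial fibration with fiber $Q$, so it induces an isomorphism on the cohomology of $\calO$. Thus $q^*\kappa(\calE)$ is nonzero on $Q'$, and a fortiori on $U$.
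\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_global}]
By Proposition \ref{prop_obstruction}, it suffices to verify the assumption of Proposition \ref{prop_global}. In case (1) we have $d=1$, and we take for $\calE$ the restriction of $\calO(-1)$ from $\bbP(N)$. The simple edge defines a subgroup $\SL_3\subset G$, and its orbit through the base point of $G/P$ is a linear $\bbP^2=\Grass(1,3)$.

In case (2), $G/P$ parametrizes direct summands of rank $r$ in the standard representation, which are required to be isotropic if $G\neq\GL_n$. We take for $\calE$ the tautological subbundle. Since $d\leq r\leq n-2d$, we can choose (isotropic) direct summands $N_1\subset N_2$ of ranks $r-d$ and $r+2d$. The summands of rank $r$ between $N_1$ and $N_2$ form the required copy of $\Grass(d,3d)$.
\end{proof}

\subsection{Failure of the splinter property at the origin}

We now take $G=\SL_n$ and $\lambda$ as in Theorem \ref{thm_local}. The point is that the space $[Y/\Gamma]$ of \S\ref{sec_grass} can be mapped into the local scheme of $\sfS_\lambda$ at the origin. This gives the following stronger form of Theorem \ref{thm_local}.

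\begin{proposition}\label{prop_flat}
Let $R$ be the local ring of $\sfS_\lambda$ at $o$. Some open subset of $\Spec R$ carries a nonzero $\varphi$-fixed class in $H^{2d}(\calO)$. Consequently, no faithfully flat $R$-algebra with noetherian underlying topological space is a splinter.
\end{proposition}

\begin{proof}
Put $s_i=\lambda_1+\dots+\lambda_i$. This is a concave sequence with $s_0=s_n=0$. The automorphism $g\mapsto{}^tg^{-1}$ fixes $o$ and replaces $\lambda$ by $(-\lambda_n,\dots,-\lambda_1)$, which also satisfies our assumptions. So we may suppose that $s:=s_d\leq s_{n-d}$. We apply the preceding constructions to $\alpha=\varepsilon_d-\varepsilon_{d+1}$, for which $G/P=\Grass(d,n)$.

Let $\mu_1\geq\dots\geq\mu_d\geq0$ be the integers with sum $s$ that differ by at most $1$, and set
\begin{equation}
\mu=(\mu_1,\dots,\mu_d,0,\dots,0,-\mu_d,\dots,-\mu_1).
\end{equation}
We claim that $\mu\leq\lambda$, i.e., that the $i$-th partial sum of $\mu$ is at most $s_i$. For $d\leq i\leq n-d$ this follows from concavity. Among all non-increasing integer sequences of length $d$ with sum at least $s$, the sequence $(\mu_1,\dots,\mu_d)$ has the smallest partial sums. Applying this to $(\lambda_1,\dots,\lambda_d)$ and to $(-\lambda_n,\dots,-\lambda_{n-d+1})$ settles the remaining $i$. Since the $d$-th partial sums agree, we even have $o_\mu\in U$. In particular, $\mu_d\geq m$ by \eqref{eq_gap}.

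The extension $F(\mu_p)/F$ is totally tamely ramified, so $O'=O[\varpi]$ with $\varpi^d=\pi$. In the basis $1,\varpi,\dots,\varpi^{d-1}$, multiplication by $\varpi^{-s}$ is a monomial matrix with entries $\pi^{-\mu_1},\dots,\pi^{-\mu_d}$. Using blocks of sizes $3d$, $3d$ and $n-6d$, we define
\begin{equation}
f\colon L^+\mathsf{V}\longrightarrow\Gr_G,\qquad (a,b)\longmapsto\begin{pmatrix}1&a\varpi^{-s}b&0\\0&1&0\\0&0&1\end{pmatrix}\cdot o.
\end{equation}
This map sends the origin to $o$. It is $\Gamma$-invariant, because $\Gamma$ commutes with $\varpi$.

Let $(a,b)$ be a geometric point of $L^+\mathsf{V}^\circ$. After conjugating by a block diagonal element of $L^+G$, we may assume that the image of $a$ is spanned by the first $d$ basis vectors and that $a\varpi^{-s}b=\diag(\pi^{-\mu_1},\dots,\pi^{-\mu_d},0,\dots,0)$. The matrix defining $f(a,b)$ is then the direct sum of an identity matrix and the $d$ matrices
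\begin{equation}
\begin{pmatrix}1&\pi^{-\mu_i}\\0&1\end{pmatrix}=
\begin{pmatrix}1&0\\\pi^{\mu_i}&1\end{pmatrix}
\begin{pmatrix}\pi^{-\mu_i}&0\\0&\pi^{\mu_i}\end{pmatrix}
\begin{pmatrix}\pi^{\mu_i}&1\\-1&0\end{pmatrix}.
\end{equation}
So $f(a,b)$ lies in the orbit of $o_\mu$, and hence in $U$. The left factors are trivial modulo $\pi^m$, and the middle factors form $\mu(\pi)^{-1}$ up to a permutation of the last $n-d$ coordinates. By Lemma \ref{lem_q}, it follows that $q(f(a,b))$ is the image of $a$ modulo $\pi^m$.

As $L^+\mathsf{V}$ is reduced and $L^+\mathsf{V}^\circ$ is dense in it, $f$ factors through $\sfS_\lambda$. It maps $\Spec A$ to $\Spec R$, and thus induces a map
\begin{equation}
\bar f\colon[Y/\Gamma]\longrightarrow U_R:=U\cap\Spec R.
\end{equation}
By the previous paragraph, $q\circ\bar f$ is the composition of $\rho$ with the inclusion induced by $\Grass(d,3d)\subset\Grass(d,n)$. Indeed, $Y$ is reduced and the target is a separated scheme, so this can be checked on geometric points. Let $\calE$ be the tautological subbundle on $\Grass(d,n)$, and let $\eta\in H^{2d}(U_R,\calO)$ be the restriction of $q^*\kappa(\calE)$. Then $\eta$ is fixed by $\varphi$, and $\bar f^*\eta=\rho^*\kappa(\calT)$ is nonzero by Lemma \ref{lem_nonvanishing}.

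Finally, let $R\to R'$ be faithfully flat, and let $U_{R'}\subset\Spec R'$ be the preimage of $U_R$. The pullback of $\eta$ to $H^{2d}(U_{R'},\calO)=H^{2d}(U_R,\calO)\otimes_RR'$ is nonzero and fixed by $\varphi$. So the last assertion follows from Proposition \ref{prop_obstruction}.
\end{proof}

Taking $R'=R$ proves Theorem \ref{thm_local}. The perfection of a flat map is flat, so we can also take $R'=(\widehat{R}_0)^{\pf}$ for any deperfection $R_0$ of $R$. By Lemma \ref{lem_basic}, this ring is not the perfection of a splinter.

\begin{proof}[Proof of Corollary \ref{cor_new}]
Local rings of noetherian splinters are splinters, so the first claim follows from Theorem \ref{thm_local} and Lemma \ref{lem_basic}. For the second one, suppose that a pointed perfect scheme $(Z,z)$ admits perfectly smooth maps, in the sense of \cite[Appendix A]{Zhu17}, to $(\sfS_\lambda,o)$ and to the perfection of a strongly $\varphi$-regular variety $X_0$. Near $z$, the scheme $Z$ is the perfection of a smooth $X_0$-scheme. The latter is strongly $\varphi$-regular, so its local rings are splinters, see \cite{HH89}. By Lemma \ref{lem_basic}, $\calO_{Z,z}$ is a splinter. But it is faithfully flat over $R$, contradicting Proposition \ref{prop_flat}. The last claim holds because affine Schubert varieties in equicharacteristic have globally $\varphi$-regular deperfections by \cite[Theorem 5.3]{CL25}.
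\end{proof}

Our method says nothing about $\SL_2$, nor about a fixed group over $\bbQ_p$ when $p$ is large. In view of the role played by $\Gamma$, we ask the following.

\begin{question}
Assume that $G(F)$ has no element of order $p$. Are all the perfect schemes $\sfS_\lambda$ globally $+$-regular?
\end{question}

\section{Abstract Demazure varieties}

In this last section, which is independent of the previous ones, we construct a tower of $\bbP^1$-bundles on which an ordinary elliptic curve can be contracted.

\begin{proof}[Proof of Theorem \ref{thm_bsdh}]
Choose a cubic form $g(x,y,z)$ over $k$ which defines an ordinary elliptic curve and satisfies $g(0,0,1)\neq0$. Let $Z$ be the $\bbP^2$-bundle of lines in $\calO(-1)^{\oplus2}\oplus\calO$ over $\bbP^2$. It has homogeneous coordinates $x,y,z$ of degree $(1,0)$, fiber coordinates $u,v$ of degree $(-1,1)$, and a fiber coordinate $w$ of degree $(0,1)$. The morphism
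\begin{equation}
[w:xu:yu:zu:xv:yv:zv]\colon Z\longrightarrow\bbP^6
\end{equation}
maps $Z$ onto the cone over $\bbP^2\times\bbP^1$. It contracts the plane $\{u=v=0\}$ to the vertex and is an isomorphism over the complement of the vertex. Consider the hypersurface
\begin{equation}
X'=\{x^4u+y^4v+g(x,y,z)w=0\}\subset Z.
\end{equation}
The forms $x^4,y^4,g$ have no common zero, so $X'\to\bbP^2$ is a Zariski locally trivial $\bbP^1$-bundle.

Let $\Sigma=\{xy'=yx'\}\subset\bbP^2\times\bbP^1$ be the blow-up of $\bbP^2$ at $[0:0:1]$, which is a $\bbP^1$-bundle over $\bbP^1$ with a section. The $\bbP^1$-bundle $X=X'\times_{\bbP^2}\Sigma\to\Sigma$ also has a section, given by $w=0$ and $[u:v]=[y'^4:-x'^4]$. Thus $X$ is a BSDH threefold. Let $\calL$ be the pullback to $X$ of $\calO_{\bbP^6}(1)$. As $X\to X'$ is the blow-up of a smooth curve, the Stein factorization $S$ of $\calL$ is also that of $X'\to\bbP^6$. The map $h\colon X'\to S$ contracts
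\begin{equation}
C=X'\cap\{u=v=0\}\simeq\{g=0\}
\end{equation}
to a point $s$, and is an isomorphism over $S\setminus\{s\}$. In particular, $\calL$ is big.

We now pass to perfections without changing the notation. Since $C$ is ordinary, $H^1(C,\calO)\neq0$. By base change for perfect schemes, see \cite[Lemma 3.18]{BS17}, we get $H^1(h^{-1}(S'),\calO)\neq0$ for any affine neighborhood $S'$ of $s$. As $C$ has codimension $2$ in the perfection of a smooth variety, $H^1_C(X',\calO)=0$. So we obtain an injection
\begin{equation}
H^1(h^{-1}(S'),\calO)\hookrightarrow H^1(S'\setminus\{s\},\calO)=H^2_s(S,\calO).
\end{equation}
Since $S$ has dimension $3$, it is not Cohen--Macaulay.
\end{proof}

\begin{remark}
In this example, the first higher direct image of $\calO_X$ along $X\to S$ is nonzero. So Lemma 4.16 and Corollary 4.17 of \cite{CL25} do not hold for all abstract BSDH varieties. The argument given there shows that certain maps $Y_i\to X_i\times S$ contract no curves, which makes them finite but not necessarily injective. This issue does not arise for Demazure resolutions of Schubert varieties, where one can use the partial convolution varieties, and the results of \cite{CL25} quoted above are unaffected.
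\end{remark}

\end{document}
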